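\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\ZZ}{{\bf Z}}
\newcommand{\RR}{{\bf R}}

\begin{document}
\title{Phase separation in the totally asymmetric exclusion process with site disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the totally asymmetric simple exclusion process whose jump rates are i.i.d.\ over the sites, bounded, and bounded away from zero. Its flux is constant on an interval $[\rho_c,1-\rho_c]$ of densities. Tripathy and Barma predicted in 1997 that at densities inside this plateau the system separates into two phases. We prove that for almost every environment no invariant measure has its density inside the plateau. Under a mild condition on the lower tail of the rates we also show how the separation takes place. A uniform initial state breaks up into domains of densities $\rho_c$ and $1-\rho_c$, whose length at time $t$ is $t$ up to logarithmic factors. In the stationary state on a ring of $L$ sites the domains have length $L$ up to logarithmic factors. The proofs represent the interface as an envelope of elementary solutions, in which the dynamical noise is negligible compared with the frozen randomness.
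\end{abstract}

\section{Introduction}

This paper is about phase separation in the totally asymmetric simple exclusion process (TASEP) with site disorder. In this model a particle at $x$ jumps to $x+1$ at rate $\alpha_x$ if $x+1$ is vacant, and the rates $\alpha_x$ are i.i.d.\ and fixed for all time. Tripathy and Barma \cite{TB1,TB2} studied it by simulations and mean field theory. They found that the current does not depend on the density in an interval $[\rho_c,1-\rho_c]$, and that in this regime the particles segregate into regions of densities $\rho_c$ and $1-\rho_c$. Krug \cite{Kr} argued that, starting from a uniform state, these regions grow linearly in time up to logarithmic corrections.

The picture is as follows. Long stretches of slow sites act as bottlenecks. Each has a capacity slightly above the maximal current of the infinite system. A queue builds up behind a bottleneck and a depleted region forms ahead of it, until both are absorbed by the domains of a narrower bottleneck farther away. This never ends, and so no homogeneous state is reached. We prove that invariant measures with density in $(\rho_c,1-\rho_c)$ do not exist, that the two predicted densities appear, and that the domains grow at the predicted speed up to powers of the logarithm.

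Our method comes from Sepp\"al\"ainen's work \cite{Se02} on the diffusive fluctuations of Hammersley's process, which combines two observations. (i) The interface is the envelope of elementary interfaces started from single points. (ii) The noise in these is of lower order than the randomness present at time zero, so to the relevant precision the interface is a deterministic functional of the latter. In \cite{Se02} the frozen randomness is the initial condition, and order $t^{1/2}$ dominates order $t^{1/3}$. Here it is the environment. Its effect is of order $t$ up to logarithms, and it dominates dynamical noise of order at most $t^{1/2}$. Once the noise is discarded, the functional that remains is homogeneous in time. We can then insert waiting periods into a minimizing path, or cut them out, and this determines the slope of the interface.

To carry this out we must separate the capacities of competing bottlenecks, for which there is no formula. This is done in Section \ref{bottle}, in the spirit of Wegner's estimate for random operators. We show that changing one well chosen rate lowers the capacity of a narrow bottleneck by a definite amount.

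The hydrodynamic limit of the model, with a concave flux, was proved in \cite{Se99}; see \cite{BGRS} for more general systems. Bahadoran and Bodineau \cite{BB2} proved that the flux has a plateau for dilute disorder under a tail assumption. Sly \cite{Sly} proved this for general i.i.d.\ disorder. These are the closest earlier results, and we use the comparison behind Sly's proof. They concern the flux, and a flat piece of the flux does not by itself exclude homogeneous equilibria. As far as we know, the phase separation itself, which is discussed in \cite{Kr,BB1,BB2}, has remained unproved.

More is known in two neighboring models. If the random rates are attached to the particles, there are product invariant measures and the transition can be analyzed explicitly \cite{KF,SK,AFGL}. For a single slow bond \cite{JL}, the reduction of the current was proved in \cite{BSS1}, and the resulting two-density invariant measure was constructed in \cite{BSS2}. With site disorder the invariant measures are unknown, and on $\ZZ$ there is no narrowest bottleneck.

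{\it Plan of the paper.} Section \ref{results} states the results and sets up the envelope formula. Section \ref{means} treats the mean of the elementary solutions. Sections \ref{bottle} and \ref{paths} contain the estimates for bottlenecks and for paths. The two theorems are proved in Sections \ref{pf1} and \ref{pf2}.

\section{Results}\label{results}

The rates $(\alpha_x:x\in\ZZ)$ are i.i.d., bounded and not a.s.\ constant, with a positive essential infimum. We choose the time unit so that this infimum is $1$. Thus $1\le\alpha_x\le\Lambda$ for a constant $\Lambda$. We write $P^\alpha,E^\alpha$ for the law and expectation in a fixed environment, and $P,E$ when the environment is averaged too. The occupation variables are $\eta_x(t)\in\{0,1\}$.

The flux $f(\rho)$ of the hydrodynamic limit \cite{Se99} has maximum $1/4$, and
\[
\{\rho: f(\rho)=1/4\}=[\rho_c,1-\rho_c]\qquad\text{with }\rho_c<1/2
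\]
by \cite{Sly}. We recall the reasons in Sections \ref{means} and \ref{bottle}. Put $m=1-2\rho_c>0$.

\subsection{Invariant measures}

\begin{thm}\label{thm1}
For almost every $\alpha$ the following holds. If $\nu$ is any invariant probability measure of the process in the environment $\alpha$, then $\nu$-almost every configuration $\eta$ satisfies
\[
\liminf_{n\to\infty}\frac1n\sum_{x=-n+1}^{0}\eta_x\le\rho_c
\qquad\text{or}\qquad
\limsup_{n\to\infty}\frac1n\sum_{x=1}^{n}\eta_x\ge1-\rho_c .
\]
In particular, $\nu$ gives no mass to the configurations whose asymptotic densities to the left and to the right both lie in $(\rho_c,1-\rho_c)$.
\end{thm}

Consequently, if $\nu^\alpha$ is invariant for almost every $\alpha$ and the joint law of $(\alpha,\eta)$ is ergodic under spatial shifts, then its density lies outside $(\rho_c,1-\rho_c)$.

\subsection{Coarsening, and the stationary state on a ring}

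For the second theorem we assume that, for some $a\in(0,\infty)$,
\begin{equation}\label{tail}
P(\alpha_0\le1+\zeta)\ge\zeta^{a}\qquad\text{for all small }\zeta>0 .
\end{equation}
This covers the two-valued rates of \cite{TB1}, every law with an atom at its minimum, and the uniform law on an interval. The empirical profile of $\eta$ on scale $w$ is the measure
\[
M_w(\eta)=\frac1w\sum_{|x|\le w}\eta_x\,\delta_{x/w}
\]
on $[-1,1]$. Limits of these measures refer to the weak topology. For $\rho\in(\rho_c,1-\rho_c)$ let $\varrho$ be a random variable with
\[
P(\varrho=\rho_c)=1-P(\varrho=1-\rho_c)=\frac{1-\rho_c-\rho}{1-2\rho_c}.
\]

\begin{thm}\label{thm2}
Assume {\rm(\ref{tail})}. There is a constant $A<\infty$ such that the following statements hold under $P$ for every $\rho\in(\rho_c,1-\rho_c)$.

{\rm(i)} Start the process on $\ZZ$ from i.i.d.\ Bernoulli$(\rho)$ variables independent of $\alpha$. If $t^{2/3}\le w(t)\le t/(\log t)^A$, then $M_{w(t)}(\eta(t))\to\varrho\,dx$ in distribution as $t\to\infty$.

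{\rm(ii)} For the same process, if $w(t)\log t/(t\log\log t)\to\infty$, then $M_{w(t)}(\eta(t))\to\rho\,dx$ in probability.

{\rm(iii)} Let $\eta^L$ have the stationary distribution of the process on $\ZZ/L\ZZ$ with rates $\alpha_1,\dots,\alpha_L$ and $N_L$ particles, where $N_L/L\to\rho$. If $L^{2/3}\le w(L)\le L/(\log L)^A$, then $M_{w(L)}(\eta^L)\to\varrho\,dx$ in distribution as $L\to\infty$.
\end{thm}

\subsubsection{Remark}
By (i), a typical window of length $t/(\log t)^A$ is filled by one of the two pure phases. By (ii), windows of length $t/\sqrt{\log t}$ already contain both, in the proportions required by conservation of mass. So the coarsening exponent is $1$. We do not identify the power of the logarithm. Likewise (iii) gives the size of the domains on the ring only up to logarithms. We do not prove that there are exactly two of them.

\subsection{Graphical construction and the envelope formula}

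Define the height function by $h(0,0)=0$ and $h(x,t)-h(x-1,t)=1-2\eta_x(t)$, with $h(x,\cdot)$ increasing by $2$ at each jump from $x$ to $x+1$. On each {\it column} $\{x\}\times\RR$ put an independent Poisson process of {\it marks} with rate $\alpha_x$. The dynamics is
\begin{equation}\label{update}
h(x,t)=\min\{h(x-1,t-),h(x+1,t-)\}+1\qquad\text{at a mark }(x,t).
\end{equation}
For the ring we extend the rates, marks and occupation variables periodically to $\ZZ$.

A {\it path} moves forward in time. It consists of finitely many instantaneous steps between neighboring columns, and of vertical segments $\{z\}\times(s,s']$ that contain no marks. Its {\it cost} is its number of steps. Let $H(y,s;x,t)$ be the least cost of a path from $(y,s)$ to $(x,t)$. Then
\begin{equation}\label{env}
h(x,t)=\min_{y}\{h(y,s)+H(y,s;x,t)\},\qquad 0\le s\le t .
\end{equation}
Across a single mark this is a restatement of (\ref{update}), and the general case follows by composition. Formula (\ref{env}) is the variational coupling of \cite{Se99,Se02} written in terms of paths. The elementary solution $H(y,s;\cdot,t)$ is the interface started at time $s$ from the wedge $|\cdot-y|$.

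A {\it minimizer} for $(x,t)$ is a path that attains the minimum in (\ref{env}) with $s=0$. The cost of any portion of a minimizer equals the increment of $h$ between the endpoints of that portion.

For an interval $I\subseteq\ZZ$ with at least two columns, $H^I$ is the least cost among paths that stay in $I$. Put
\[
F^I(y,x,\tau)=E^\alpha H^I(y,s;x,s+\tau),\qquad F=F^{\ZZ}.
\]
This does not depend on $s$. Below, $C$ and $\kappa$ are positive constants that may change from line to line.

\section{Mean costs and the plateau}\label{means}

Concatenation of paths gives the triangle inequality for $H^I$ and $F^I$. Time reversal of the marks gives $F^I(y,x,\tau)=F^I(x,y,\tau)$. The cost $H^I$ is nondecreasing when its time interval is enlarged. A path can dodge a mark with two extra steps, so $F^I$ is $2\Lambda$-Lipschitz in $\tau$.

For finite $I$ the subadditive ergodic theorem gives the $P^\alpha$-a.s.\ limit
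\[
c(I)=\lim_{\tau\to\infty}\tau^{-1}H^I(y,0;y,\tau)=\inf_{\tau>0}\tau^{-1}F^I(y,y,\tau),
\]
which does not depend on $y\in I$. We call it the {\it speed} of $I$. It is nondecreasing in the rates and nonincreasing in $I$. It is twice the stationary current of the open TASEP on $|I|-1$ sites, whose entry and exit rates are those of the two end columns. When all rates equal $1$, the current on $N$ sites is $(N+2)/(4N+2)$ \cite{DDM}. Hence
\begin{equation}\label{exact}
\frac1{\mu_{|I|}}\le c(I)\le\frac{\max_{x\in I}\alpha_x}{\mu_{|I|}},
\qquad\text{where }\ \mu_n=2-\frac3{n+1}.
\end{equation}
In particular $c(I)>1/2$, and on $\ZZ$ we have $\inf_Ic(I)=1/2$ for almost every $\alpha$.

\begin{lm}\label{basic}
{\rm(a)} For finite $I$ and $x,y\in I$,
\[
c(I)\tau\le F^I(y,x,\tau)\le c(I)\tau+2|I| .
\]

{\rm(b)} For every $I$, every $\alpha$, all $x,y\in I$ and $z>0$,
\[
P^\alpha\big(|H^I(y,0;x,\tau)-F^I(y,x,\tau)|>z\big)\le2\exp\big(-\kappa\min\{z^2/\tau,\,z\}\big).
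\]
\end{lm}

\begin{proof}
(a) By symmetry, $2F^I(y,x,\tau)\ge F^I(y,y,2\tau)\ge2c(I)\tau$. In the other direction, any path in $I$ during $[j\tau,(j+1)\tau]$ costs at least $H^I(y,j\tau;x,(j+1)\tau)-2|I|$. Sum over $j$ and use the law of large numbers.

(b) We use Wu's inequality \cite{Wu}. Let $X$ be an integrable functional of a Poisson process, and let $D_\xi X$ be its change when the point $\xi$ is added. If $|D_\xi X|\le\beta$, and the integral of $(D_\xi X)^2$ against the intensity is at most $\sigma^2$, then each tail of $X-EX$ at level $z$ is at most $\exp\{-\frac z{2\beta}\log(1+\beta z/\sigma^2)\}$. For $X=H^I$ we have $0\le D_\xi X\le2$, and $D_\xi X=0$ unless $\xi$ lies on a fixed optimal path. So we may take $\beta=2$ and $\sigma^2=4\Lambda\tau$. This applies equally to the periodic marks of the ring.
\end{proof}

In the rest of this section the process lives on $\ZZ$. Letting $I\uparrow\ZZ$ in (a) gives $F(y,x,\tau)\ge\tau/2$. The macroscopic wedge solution
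\[
\phi(v)=\lim_{\tau\to\infty}\tau^{-1}EH(0,0;\lfloor v\tau\rfloor,\tau)
\]
is even, and $\phi\ge\phi(0)=1/2$. The flux is its conjugate \cite{Se99}:
\[
2f(\rho)=\inf_v\{\phi(v)-(1-2\rho)v\}.
\]
Thus $f(\rho)=1/4$ exactly when $|1-2\rho|\le\inf_{v>0}(\phi(v)-\frac12)/v$. By subadditivity this says that
\begin{equation}\label{mdef}
m=\inf_{n\ge1,\ \tau>0}\frac{EF(0,n,\tau)-\tau/2}{n}.
\end{equation}
The next lemma shows that nothing is gained by letting $\tau$ depend on the environment.

\begin{lm}\label{king}
Let $G(y,x)=\inf_{\tau\ge0}\{F(y,x,\tau)-\tau/2\}$. Then $\lim_{n\to\infty}G(0,n)/n\ge m$ almost surely.
\end{lm}

\begin{proof}
$G$ is subadditive and $0\le G(y,x)\le|x-y|$. By Kingman's theorem $G(0,n)/n$ converges a.s.\ to $\lim EG(0,n)/n$. Fix $n$. Choose a measurable $\tau_1=\tau_1(\alpha)$ with finitely many values such that
\[
E[F(0,n,\tau_1)-\tau_1/2]\le EG(0,n)+1 .
\]
Let $\tau_j$ be the same function of the environment shifted by $(j-1)n$, and let $\bar\tau=E\tau_1$. By the ergodic theorem, $E|\tau_1+\dots+\tau_k-k\bar\tau|=o(k)$. So (\ref{mdef}), the Lipschitz property and the triangle inequality give
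\[
k\bar\tau/2+mkn\le EF(0,kn,k\bar\tau)\le k\,EF(0,n,\tau_1)+o(k).
\]
Hence $EG(0,n)\ge mn-1$.
\end{proof}

\section{Estimates for bottlenecks}\label{bottle}

This section concerns the speed $c(I)$ as a function of the rates. We use its last-passage representation. Put $a_x=1/\alpha_x\le1$. In the process restricted to $I$, column $x$ reaches height $k$ at an exponential time of mean $a_x$ after its neighbors in $I$ have reached height $k-1$. So give the vertices $(x,k)$, with $x\in I$ and $x+k$ even, the weights $a_x\omega_{x,k}$, where the $\omega_{x,k}$ are i.i.d.\ mean one exponentials. Consider lattice paths with steps $(\pm1,1)$. Then
\[
\mu(I)=1/c(I)
\]
is the maximal weight per level, in the limit of many levels. For $v\in\RR^I$ let $\Psi(v)$ be the same limit for the weights $a_x\omega_{x,k}+v_x$. It exists by superadditivity and does not depend on the endpoints. The function $\Psi$ is convex and nondecreasing, and $\Psi(0)=\mu(I)$.

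We need three facts. Expectations in these facts and in Lemma \ref{penalty} are over $\omega$.

(F1) The maximal weight $X$ of a lattice path with $j$ vertices between two given vertices of an interval $K$ satisfies $EX\le(j-1)\mu(K)+1$. Indeed, join such a path to an independent copy reflected in the last level. This produces a path that returns to its column in $2j-2$ steps, with mean weight at least $2EX-2$ when the first vertex is omitted. By superadditivity this mean is at most $(2j-2)\mu(K)$.

(F2) If $X$ is a maximum of weights of lattice paths with $j$ vertices, then $Ee^{\beta(X-EX)}\le e^{C_1\beta^2j}$ for $|\beta|\le1/C_1$, with an absolute constant $C_1$. This is the inequality of Bobkov and Ledoux \cite{BL} for functions of independent exponentials whose gradient has supremum norm at most $1$ and squared Euclidean norm at most $j$.

(F3) If $v\ge0$ and $a'_x\ge a_x+v_x$ for all $x$, then $\Psi(v)$ is at most the value of $\mu(I)$ for the means $a'_x$. The reason is that $a\omega+(a'-a)$ is smaller than $a'\omega$ in the convex order, and the maximal weight is convex and nondecreasing in each vertex weight. Comparisons of this type go back to van den Berg and Kesten \cite{BK}. Its use in this model is in essence Sly's \cite{Sly}.

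For completeness, here is how (F3) gives $m>0$. Take $k>n$ with $k+n$ even. The interface started from the wedge at $0$ reaches height $k$ in column $n$ at the last-passage time from $(0,2)$ to $(n,k)$. Every such lattice path visits the columns $0,\dots,n$. The comparison in (F3) with $a'\equiv1$, together with (F1), bounds the mean of this time by $2k-\sum_{x=0}^n(1-a_x)$. With (F2) and the trivial bound $\phi(v)\ge v$, this gives $\phi(v)\ge\frac12+\frac v2(1-Ea_0)$ for $v>0$. Hence $m\ge(1-Ea_0)/2>0$.

The first lemma says that if an interval does better than its parts, then the columns that separate the parts have a definite influence.

\begin{lm}\label{penalty}
There is an absolute constant $\kappa_0>0$ with the following property. Let $\emptyset\ne S\subseteq I$, $\nu\ge0$ and $\delta\in(0,1)$. Suppose that $\mu(K)\le\nu$ for every component $K$ of $I\setminus S$ with $|K|\ge2$, and that $\mu(I)\ge\nu+2\delta$. Then there are $p_x\ge0$ such that
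\[
\Psi(v)\ge\mu(I)+\sum_{x\in I}p_xv_x\quad\text{for all }v,\qquad\qquad\sum_{x\in S}p_x\ge\kappa_0\delta^3 .
\]
\end{lm}

\begin{proof}
Let $p$ be a subgradient of $\Psi$ at $0$. It is nonnegative by monotonicity. Put $s=1/(\kappa_0\delta^2)$. It suffices to show that $\Psi(-s{\bf 1}_S)\le\nu+\delta$, because then $s\sum_{x\in S}p_x\ge\mu(I)-\nu-\delta\ge\delta$.

Subtract $s$ from the weights in the columns of $S$. Consider lattice paths that start and end in a fixed column of $S$, and omit the first vertex. Cut such a path after each visit to $S$. Every piece consists of $j\ge0$ vertices in one component of $I\setminus S$, followed by one vertex in $S$. The first and last of the $j$ vertices are in end columns of the component. Given the preceding vertex and $j$, there are therefore at most $8$ choices for these two columns and the final column.

For each choice the maximal weight $X$ of the piece has $EX\le\nu j+2-s$, by (F1). Take $\beta=\delta/(2C_1)$. By (F2),
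\[
E\exp\{\beta(X-(\nu+\delta)(j+1))\}\le e^{\beta(2-s)}e^{-\beta\delta(j+1)/2}.
\]
The sum of this bound over $j$ and the choices is at most $32C_1\delta^{-2}e^{\beta(2-s)}$. This is at most $1/2$ for all $\delta\in(0,1)$ if $\kappa_0$ is small enough.

Different pieces use different levels, so their weights are independent. Sum over all sequences of pieces. The maximal weight $X_n$ over $n$ steps then satisfies
\[
E\exp\{\beta(X_n-(\nu+\delta)n)\}\le\sum_{i\ge1}2^{-i}=1 .
\]
By Jensen's inequality, $EX_n\le(\nu+\delta)n$.
\end{proof}

Fix $\theta\in(0,1)$ such that $P(a_0\le1-\theta)>0$, and call a column {\it fast} if $a_x\le1-\theta$. A {\it run} of $I$ is a maximal subinterval of $I$ without fast columns.

\begin{lm}\label{runs}
There is $\kappa_1>0$ such that, for all $\ell\ge1$, every finite interval $I$ with no run longer than $\ell$ satisfies $\mu(I)\le2-\kappa_1\ell^{-3}$. Consequently $c(I)\ge\frac12+\frac14\kappa_1\ell^{-3}$.
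\end{lm}

\begin{proof}
Let $S$ be the set of fast columns in $I$. If $S$ is empty, use (\ref{exact}). Otherwise take $\nu=\mu_\ell$ and $\delta=1/(\ell+1)$. Either $\mu(I)<\nu+2\delta=2-\delta$, or Lemma \ref{penalty} applies. In the second case (F3) and (\ref{exact}) give $2\ge\Psi(\theta{\bf 1}_S)\ge\mu(I)+\theta\kappa_0\delta^3$.
\end{proof}

From now on $R$ is a large integer, and
\begin{equation}\label{scales}
\ell_0=\lfloor(\log R)^{1/4}\rfloor,\qquad\gamma=(\log R)^{-19},\qquad W=\lceil(\log R)^{44}\rceil .
\end{equation}
A {\it window} is an interval of $W$ columns. Let $q(c)=P(c(I)\le c)$ for a window $I$. The next lemma shows that the lower tail of this distribution has no abrupt end.

\begin{lm}\label{wegner}
Assume {\rm(\ref{tail})}. For large $R$ and all $c\le\frac12+(\log R)^{-4/5}$,
\[
q(c-\gamma)\ge W^{-1}(\log R)^{-5a}\big(q(c)-R^{-10}\big).
\]
\end{lm}

\begin{proof}
Put $k=\lceil(\log R)^2\rceil$ and $\delta=1/(8k^2)$. Call a run of the window $I$ long if its length exceeds $\ell_0$. Let $T$ consist of the long runs and their neighboring columns in $I$.

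If $|T|>k$, the long runs have total length at least $k/3$. Then $I$ contains $n=\lfloor k/(6\ell_0)\rfloor$ disjoint intervals of $\ell_0$ columns, none of them fast. This has probability at most $(We^{-\kappa\ell_0})^n$. Since $\log W=o(\ell_0)$, we get $P(|T|>k)\le R^{-10}$ for large $R$.

{\it Claim.} If $c(I)\le c$ and $|T|\le k$, there is $x\in I$ such that replacing $a_x$ by any value in $[1-\delta,1]$ increases $\mu(I)$ by at least $4\gamma$.

To prove the claim, note first that for large $R$
\begin{equation}\label{near2}
\mu(I)\ge2-4(\log R)^{-4/5}\ge2-\kappa_1\ell_0^{-3}+2\delta .
\end{equation}
By Lemma \ref{runs}, $I$ has a long run. This run is not all of $I$, because $k<W$. Let
\[
S=\{x\in T:a_x\le1-2\delta\}.
\]
This set contains the neighbors of the long runs, which are fast, so it is not empty. A component of $I\setminus S$ is of one of two kinds. Either it lies in a long run and has $a_x>1-2\delta$ throughout, or it has no run longer than $\ell_0$. Let $\ell\le k$ be the greatest length of a component of the first kind, with $\ell=0$ if there is none. By (\ref{exact}) and Lemma \ref{runs}, all components with at least two columns satisfy
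\[
\mu(K)\le\nu:=\max\{\mu_\ell,\ 2-\kappa_1\ell_0^{-3}\}.
\]

{\it Case 1:} $\mu(I)<\mu_\ell+2\delta$. By (\ref{near2}), $\ell\ge1$. Let $x\in S$ be a neighbor of a component of the first kind of length $\ell$. After the replacement, $I$ contains $\ell+1$ consecutive columns with means at least $1-2\delta$. Since $\mu_{\ell+1}-\mu_\ell\ge k^{-2}=8\delta$, the new value of $\mu(I)$ is at least
\[
(1-2\delta)\mu_{\ell+1}\ge\mu_\ell+4\delta\ge\mu(I)+2\delta .
\]

{\it Case 2:} $\mu(I)\ge\mu_\ell+2\delta$. By (\ref{near2}), $\mu(I)\ge\nu+2\delta$. Lemma \ref{penalty} gives $x\in S$ with $p_x\ge\kappa_0\delta^3/k$. The replacement raises $a_x$ by at least $\delta$. By (F3), the new value of $\mu(I)$ is at least $\Psi(\delta{\bf 1}_{\{x\}})\ge\mu(I)+\kappa_0\delta^4/k$.

In both cases the gain is at least $\kappa k^{-9}$, which exceeds $4\gamma$ for large $R$. This proves the claim.

Since $\mu\le2$, the replacement lowers $c(I)$ by at least $\gamma$. Let $\mathcal A_x$ be the event that $c(I)\le c$ and the column $x$ has the property in the claim. Replace $a_x$ by an independent copy, which preserves the law of the environment. By (\ref{tail}) the copy is at least $1-\delta$ with probability at least $\delta^a\ge(\log R)^{-5a}$. Hence $q(c-\gamma)\ge(\log R)^{-5a}P(\mathcal A_x)$. Now sum over the $W$ columns $x$.
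\end{proof}

Put $A_1=5a+92$, $V=\lfloor R/(\log R)^{A_1}\rfloor$ and $U=[-V,V]$.

\begin{lm}\label{threshold}
Assume {\rm(\ref{tail})}. There are numbers $c_0=c_0(R)\le\frac12+C\log\log R/\log R$ such that, with probability tending to one as $R\to\infty$,

{\rm(a)} every window that meets $U$ has speed at least $c_0$, and

{\rm(b)} some window $B\subseteq[-R,R]$ has speed at most $c_0-\gamma$.
\end{lm}

\begin{proof}
Let $c_0=\inf\{c:q(c)\ge1/(V\log R)\}$, and put $j=\lfloor\log R/(2a\log\log R)\rfloor$. With probability at least $j^{-aj}\ge R^{-1/2}$, the first $j$ rates of a window are at most $1+1/j$. In that case its speed is at most $\frac12+C/j$, by (\ref{exact}). This gives the bound on $c_0$.

At most $3V$ windows meet $U$, and each has speed less than $c_0$ with probability at most $1/(V\log R)$. This proves (a).

By right-continuity $q(c_0)\ge1/(V\log R)$. Lemma \ref{wegner} then gives $(R/W)\,q(c_0-\gamma)\to\infty$. The interval $[-R,R]$ contains at least $R/W$ disjoint windows, and their speeds are independent. This proves (b).
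\end{proof}

\section{Estimates for paths in the envelope formula}\label{paths}

In this section the process lives on $\ZZ$ or on a ring of $L\ge3R$ sites. Put
\[
\lambda=(\log R)^2,\qquad\Delta=R^{3/5},\qquad Q=[-R^2,R^2]\times[0,R^2].
\]
The first lemma removes the dynamical noise.

\begin{lm}\label{noise}
For large $R$ and every $\alpha$, with $P^\alpha$-probability at least $1-R^{-2}$,
\begin{equation}\label{conc}
|H^I(y,s;x,s')-F^I(y,x,s'-s)|\le\lambda(1+s'-s)^{1/2}
\end{equation}
holds simultaneously for $I=\ZZ$ and all windows $I$, for all $x,y\in I$ with $|x|,|y|\le2R^2$, and for all $0\le s\le s'\le R^2$.
\end{lm}

\begin{proof}
For integer times, and with $\lambda/4$ in place of $\lambda$, each inequality fails with probability at most $2e^{-\kappa\lambda}$, by Lemma \ref{basic}(b). Their number is polynomial in $R$. Other times follow by rounding, because $H^I$ is monotone in its time interval and $F^I$ is Lipschitz in $\tau$.
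\end{proof}

The next lemma is the main lower bound. A path pays for time at the speed of the narrowest bottleneck it meets, and in addition it pays almost $m$ per unit of displacement.

\begin{lm}\label{lower}
Fix $\delta\in(0,m)$. For large $R$, with $P$-probability at least $1-CR^{-2}$, the bounds {\rm(\ref{conc})} and the following statements hold.

{\rm(a)} Let $c\le\frac12+(\log R)^{-4/5}$. Consider any path in $Q$ of duration $\tau$ from column $y$ to column $x$. If all the windows it meets have speed at least $c$, then
\begin{equation}\label{main}
\text{\rm cost}\ \ge\ (c-\gamma/8)\tau+(m-\delta)|x-y|-R^{1/2}.
\end{equation}

{\rm(b)} Every path in $Q$ satisfies {\rm(\ref{main})} with $c=\frac12+\gamma$.
\end{lm}

\begin{proof}
We work on the event (\ref{conc}).

{\bf Step 1.} Cut a path as in (a) into at most $2\tau/W+1$ pieces of duration at most $W/2$. Consider a piece of duration $\tau'$. If its cost is at least $\tau'$, then its cost is at least $c\tau'$. Otherwise it makes fewer than $W/2$ steps and lies in a window. By Lemma \ref{basic}(a) and (\ref{conc}) it then costs at least $c\tau'-\lambda W^{1/2}$. Since $2\lambda W^{-1/2}\le\gamma/8$, we obtain
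\begin{equation}\label{wait}
\text{cost}\ \ge\ (c-\gamma/8)\tau-\lambda W^{1/2}.
\end{equation}
The same argument applies to every portion of the path.

{\bf Step 2.} Let $\varepsilon=\delta/5$. Partition $\ZZ$ into the windows $[jW,(j+1)W)$, which we call blocks. A block $B$ with end columns $b,b'$ is {\it good} if it has no run longer than $\ell_0$ and
\[
F^B(b,b',\tau)\ge\tau/2+(m-\varepsilon)W\qquad\text{for all }\tau\ge0 .
\]
This depends only on the rates in $B$. Its probability tends to one, by Lemma \ref{king}, the inequality $F^B\ge F$ on $\ZZ$, and $We^{-\kappa\ell_0}\to0$.

For a good block we also have $F^B(b,b',\tau)\ge c(B)\tau\ge(\frac12+\frac14\kappa_1\ell_0^{-3})\tau$, by Lemmas \ref{basic} and \ref{runs}. Combine the two bounds with weights $1-\varepsilon$ and $\varepsilon$:
\[
F^B(b,b',\tau)\ge\big(\tfrac12+\tfrac14\varepsilon\kappa_1(\log R)^{-3/4}\big)\tau+(m-2\varepsilon)W .
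\]
Now use (\ref{conc}) and $\lambda(1+\tau)^{1/2}\le(1+\tau)/\log R+\lambda^2\log R$. For large $R$, every path in $Q$ that crosses a good block in time $\tau$, in either direction and staying inside it, has
\begin{equation}\label{cross}
\text{cost}\ \ge\ c\tau+(m-3\varepsilon)W .
\end{equation}

{\bf Step 3.} Any $\lceil R^{1/3}\rceil$ consecutive blocks have independent rates, also on the ring. By Hoeffding's inequality, outside an event of probability $R^{-2}$, every such group of blocks in $[-R^2,R^2]$ contains at most a fraction $\varepsilon$ of blocks that are not good. Then the good blocks between two columns at distance $d$ have total length at least $(1-\varepsilon)d-R^{1/2}/2$.

Let the path go from $y$ to $x$, say with $d=x-y\ge0$. For each good block in $[y,x]$, select the portion of the path that ends at its first visit to the right end of the block and begins at the last preceding visit to the left end. These portions do not overlap. Apply (\ref{cross}) to them, and apply (\ref{wait}) to the at most $d/W+2$ remaining portions. The total cost is at least
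\[
(c-\gamma/8)\tau+(m-3\varepsilon)\big((1-\varepsilon)d-R^{1/2}/2\big)-(d/W+2)\lambda W^{1/2}.
\]
This implies (\ref{main}) for large $R$, and proves (a).

{\bf Step 4.} Outside an event of probability $R^{-2}$, the interval $[-2R^2,2R^2]$ has no run longer than $C\log R$. By Lemma \ref{runs}, all windows in it then have speed at least $\frac12+\kappa(\log R)^{-3}\ge\frac12+\gamma$. So (b) follows from (a).
\end{proof}

We also need the matching upper bound.

\begin{lm}\label{upper}
Fix $\delta>0$. There is $b>0$ such that the following holds with probability tending to one as $R\to\infty$. For all $x,x'\in[-R,R]$ with $d=|x-x'|\ge\Delta$, there is $\tau\in[bd/2,bd]$ with
\[
F(x',x,\tau)\le\tau/2+(m+\delta)d .
\]
\end{lm}

\begin{proof}
By (\ref{mdef}) and monotone convergence, we can fix $n_0\ge1$, $\tau_0>0$ and $n_1$ such that the variables
\[
Y_z=F^{[z-n_1,\,z+n_0+n_1]}(z,z+n_0,\tau_0)
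\]
have mean at most $\tau_0/2+(m+\delta/2)n_0$. They are bounded and have a finite range of dependence.

By symmetry assume $x'<x$. Put $k=\lfloor d/n_0\rfloor$, $\tau=k\tau_0$ and $b=\tau_0/n_0$. The triangle inequality gives $F(x',x,\tau)\le\sum_{i<k}Y_{x'+in_0}+n_0$. Split this sum into a bounded number of sums of independent terms. Hoeffding's inequality shows that the desired bound fails with probability at most $Ce^{-\kappa\Delta}$. A union bound over $x,x'$ finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{pf1}

By the Borel--Cantelli lemma and Fubini's theorem, almost every $\alpha$ has the following two properties. First, $\inf_Ic(I)=1/2$. Second, $P^\alpha$-a.s., for each rational $\delta\in(0,m)$ the conclusions of Lemma \ref{lower} hold for all large $R$. Neither property involves the initial configuration. Fix such an $\alpha$.

For any initial configuration, any finite $I$ and any $z\in I$, formula (\ref{env}) gives $h(0,t)\le2|z|+H^I(z,0;z,t)$. Therefore
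\begin{equation}\label{slow}
\limsup_{t\to\infty}h(0,t)/t\le1/2\qquad P^\alpha\text{-a.s.}
\end{equation}

Now let the initial configuration violate both inequalities of the theorem. Then there are $u\in(0,m)$ and $K<\infty$ such that $h(y,0)\ge-u|y|-K$ for all $y$. Take a rational $\delta\in(0,m-u)$ and $R=\lceil t\rceil$. Suppose a minimizer for $(0,t)$ starts at $y$. Its cost is at least $|y|$, so
\[
(1-u)\cdot\text{cost}\le h(0,t)+K .
\]
By (\ref{slow}), the minimizer lies in $Q$ for large $t$. Lemma \ref{lower}(b) now gives
\[
h(0,t)\ge-u|y|-K+\big(\tfrac12+\tfrac78\gamma\big)t+(m-\delta)|y|-R^{1/2}
\ge\tfrac t2+\tfrac78\gamma t-K-R^{1/2}.
\]
Hence $h(0,t)-t/2\to+\infty$, $P^\alpha$-a.s.

Finally, start the process from an invariant measure $\nu$. The sequence $S_n=h(0,n)-n/2$ then has stationary increments. Kesten's theorem \cite{Ke} states that for such a sequence $\liminf S_n/n>0$ almost surely on the event $\{S_n\to+\infty\}$. By (\ref{slow}) this event has probability zero. So the configurations that violate both inequalities have $\nu$-measure zero. \qed

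\section{Proof of Theorem \ref{thm2}}\label{pf2}

We treat the line and the ring together, with $A=A_1+22$. On the line, put $R=\lfloor t/(\log t)^{20}\rfloor$. On the ring, put $R=\lfloor L/3\rfloor$ and run the stationary process up to time $t=R(\log R)^{20}$. In both cases, for large $R$,
\begin{equation}\label{sizes}
\gamma t\ge R\log R,\qquad t\le R(\log R)^{21},\qquad\lambda t^{1/2}=o(\Delta).
\end{equation}
Fix $u\in(|1-2\rho|,m)$ and $\delta\in(0,m-u)$. With probability tending to one,
\begin{equation}\label{init}
|h(y,0)|\le u|y|+4R\qquad\text{for all }y .
\end{equation}
On the line this is the law of large numbers. On the ring it holds because $|h(y,0)-(1-2N_L/L)y|\le L$.

In Sections \ref{growth}--\ref{sharp} we work, for large $R$, on the event where (\ref{init}) and the conclusions of Lemmas \ref{threshold}, \ref{lower} and \ref{upper} hold. Its probability tends to one.

\subsection{The growth rate near the origin}\label{growth}

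A path may wait in the window $B$ of Lemma \ref{threshold}(b) and then step to $z$. By Lemma \ref{basic}(a), (\ref{conc}) and (\ref{init}),
\begin{equation}\label{hup}
h(z,s)\le(c_0-\gamma)s+CR\qquad\text{for }z\in U,\ s\le t .
\end{equation}
As in Section \ref{pf1}, it follows that minimizers for these points cost at most $Ct$, and so lie in $Q$.

The bound (\ref{hup}) controls the growth of $h$ only on average over $[0,t]$. The next lemma controls it over much shorter periods.

\begin{lm}\label{insert}
For $z\in U$ and $t/2\le s\le s'\le t$,
\[
h(z,s')-h(z,s)\le(c_0-\gamma/2)(s'-s)+\Delta .
\]
\end{lm}

\begin{proof}
Take a minimizer for $(z,s)$, and let it start at $(y,0)$. If all windows it meets had speed at least $c_0-\gamma/2$, then (\ref{main}) and (\ref{init}) would give
\[
h(z,s)\ge-u|y|-4R+(c_0-\tfrac58\gamma)s+(m-\delta)|y-z|-R^{1/2}\ge(c_0-\tfrac58\gamma)s-CR .
\]
This contradicts (\ref{hup}), because $\gamma s\ge\frac12R\log R$. So the minimizer passes through a point $(z_1,s_1)$ with $z_1$ in a window $B'$ of speed less than $c_0-\gamma/2$.

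We insert a waiting period of length $\tau=s'-s$ at this point:
\[
h(z,s')\le h(z_1,s_1)+H^{B'}(z_1,s_1;z_1,s_1+\tau)+H(z_1,s_1+\tau;z,s+\tau).
\]
The middle term is at most $(c_0-\gamma/2)\tau+2W+\lambda(1+t)^{1/2}$. The last term has the same mean as $H(z_1,s_1;z,s)=h(z,s)-h(z_1,s_1)$. By (\ref{conc}) the two differ by at most $2\lambda(1+t)^{1/2}$. The lemma follows from (\ref{sizes}).
\end{proof}

\subsection{Lower bound for the slope}

Let $x\in U$. We claim that a minimizer for $(x,t)$ is outside $U$ at some time in $[t/2,t]$. If not, let $z\in U$ be its position at time $t/2$. By Lemma \ref{threshold}(a) and (\ref{main}),
\[
h(x,t)-h(z,t/2)\ge(c_0-\gamma/8)\,t/2-R^{1/2}.
\]
By Lemma \ref{insert}, the left side is at most $2V+(c_0-\gamma/2)\,t/2+\Delta$. This contradicts (\ref{sizes}).

So the final portion of the minimizer stays in $U$, and it begins in column $-V$ or $V$ at a time not earlier than $t/2$. Choose one minimizer for each $x$. We say that $x$ is of {\it left type} if this portion begins at $-V$, and of {\it right type} if it begins at $V$.

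Let $x$ be of left type and $-V\le x'\le x$. The final portion passes through a point $(x',s')$ with $s'\ge t/2$. By (\ref{main}),
\[
h(x,t)-h(x',s')\ge(c_0-\gamma/8)(t-s')+(m-\delta)(x-x')-R^{1/2}.
\]
Subtract the bound of Lemma \ref{insert} for $h(x',t)-h(x',s')$. This gives
\begin{equation}\label{slopelow}
h(x,t)-h(x',t)\ge(m-\delta)|x-x'|-2\Delta .
\end{equation}
In the same way (\ref{slopelow}) holds when $x$ is of right type and $x\le x'\le V$.

\subsection{Upper bound for the slope}\label{sharp}

We show that
\begin{equation}\label{slopeup}
h(x,t)-h(x',t)\le(m+2\delta)|x-x'|+2\Delta\qquad\text{for all }x,x'\in U .
\end{equation}
This is trivial if $d=|x-x'|<\Delta$. Otherwise take $\tau\in[bd/2,bd]$ from Lemma \ref{upper}. Note that $\tau\le2bV=o(t)$. By (\ref{env}) and (\ref{conc}),
\[
h(x,t)\le h(x',t-\tau)+\tau/2+(m+\delta)d+\Delta .
\]
It remains to prove that
\begin{equation}\label{remove}
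h(x',t-\tau)\le h(x',t)-\tau/2+\delta d+\Delta .
\end{equation}
For this we cut a period of length $\tau$ out of a minimizer for $(x',t)$.

Let $k=\lfloor t/\tau\rfloor$. Let $z_0$ be the starting column of the minimizer, let $z_j$ be its position at time $j\tau$ for $1\le j\le k$, and put $z_{k+1}=x'$. Write $\Sigma=\sum_{j=1}^{k+1}|z_j-z_{j-1}|$, so that $|z_0|\le\Sigma+V$. Apply Lemma \ref{lower}(b) to each of the $k+1$ pieces, and use (\ref{init}):
\[
h(x',t)\ge t/2+(m-\delta-u)\Sigma-CR-(k+1)R^{1/2}.
\]
Here $kR^{1/2}\le CtR^{-1/10}$. On the other hand, $h(x',t)\le t/2+o(t)$ by (\ref{hup}). So $\Sigma=o(t)$, uniformly in $x$ and $x'$. Since $k\ge t/(2bd)$, some $j\le k$ has $|z_j-z_{j-1}|\le\delta d$.

By Lemma \ref{lower}(b), the $j$th piece costs at least $\tau/2-R^{1/2}$. Replace it by instantaneous steps from $z_{j-1}$ to $z_j$, and continue to $(x',t-\tau)$ by an optimal path. By (\ref{conc}), the cost $H(z_j,(j-1)\tau;x',t-\tau)$ of this continuation exceeds $H(z_j,j\tau;x',t)$ by at most $2\lambda(1+t)^{1/2}$. This proves (\ref{remove}), and hence (\ref{slopeup}).

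\subsection{Proof of parts (i) and (iii)}

Let $x^*$ be the largest point of left type in $U$, with $x^*=-V-1$ if there is none. All points of $U$ to the right of $x^*$ are of right type. If a point $x<x^*$ is of right type, then (\ref{slopelow}) applies to the pair $x,x^*$ in both orders. Adding the two inequalities gives $x^*-x\le2\Delta/(m-\delta)$. So all points of $U$ to the left of $x^*-C\Delta$ are of left type.

By (\ref{slopelow}) and (\ref{slopeup}), the interface on $U$ is therefore a tent. For $x'<x$ in $U$,
\begin{equation}\label{tent}
|h(x,t)-h(x',t)\mp m(x-x')|\le2\delta(x-x')+2\Delta .
\end{equation}
The upper sign applies if $x<x^*-C\Delta$, and the lower sign if $x'>x^*$.

In parts (i) and (iii) we have $\Delta=o(w)$ and $w=o(V)$. Let $\mathcal E_z$ be the event that for neither choice of sign
\[
\max_{|x-z|\le w}|h(x,t)-h(z,t)\mp m(x-z)|\le3\delta w .
\]
When (\ref{tent}) holds, $\mathcal E_z$ can occur for $|z|\le V/2$ only if $|z-x^*|\le w+C\Delta$. Under $P$ the law of $\eta(t)$ is invariant under spatial shifts, so $P(\mathcal E_z)$ does not depend on $z$. Averaging over $|z|\le V/2$ gives
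\[
P(\mathcal E_0)\le o(1)+Cw/V\longrightarrow0 .
\]
The slopes $m$ and $-m$ correspond to the densities $\rho_c$ and $1-\rho_c$. Since $\delta$ is arbitrary, every limit law of $M_w$ is concentrated on the two measures $\rho_c\,dx$ and $(1-\rho_c)\,dx$.

By shift invariance and conservation of particles, $E\eta_x(t)$ equals $\rho$ on the line and $N_L/L$ on the ring. This determines the weights of the two measures, and they are those of $\varrho$. Parts (i) and (iii) are proved.

\subsection{Proof of part (ii)}

By Lemma \ref{lower}(b) and (\ref{init}), $h(0,t)\ge t/2-CR$ with probability tending to one. Together with (\ref{hup}) and the bound on $c_0$, this gives
\[
P\Big(|h(x,t)-h(x,0)-t/2|\le\frac{Ct\log\log t}{\log t}\Big)\longrightarrow1
\]
for $x=0$. By shift invariance the probability is the same for every $x$. So for each fixed $v\in[-1,1]$, in probability,
\[
\frac{h(\lfloor vw\rfloor,t)-h(0,t)}{w}=\frac{h(\lfloor vw\rfloor,0)}{w}+o(1)\longrightarrow(1-2\rho)v .
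\]
This is the convergence of the distribution functions of $M_w(\eta(t))$ to that of $\rho\,dx$. The proof of Theorem \ref{thm2} is complete. \qed

\end{document}
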